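\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\u}{{\bf u}}
\renewcommand{\v}{{\bf v}}
\newcommand{\w}{{\bf w}}
\newcommand{\n}{{\bf n}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Dv}{\operatorname{div}}
\renewcommand{\O}{\Omega}
\newcommand{\dO}{{\partial\Omega}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bI}{{\mathbb I}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bW}{{\mathbb W}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

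\title[Degenerate Navier-Stokes equations]
{Global Weak Solutions for Degenerate Compressible Navier-Stokes Equations in Bounded Domains and with Zero Bulk Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 76N10}
\keywords{Global weak solutions, degenerate viscosity, vacuum, Navier boundary condition, Bresch-Desjardins entropy.}

\begin{document}

\begin{abstract}
We construct global weak solutions of the compressible Navier-Stokes equations with degenerate viscosity, for large data with vacuum, in two new situations. The first is a smooth bounded domain of any shape with Navier's friction law. For the system of Vasseur and Yu \cite{VY}, existence holds there for every $\gamma>1$ and in every dimension $d\ge2$, with no drag force, no symmetry and no boundary condition on the density. The second is the endpoint $\mu=\rho^{2/3}$ of the Bresch-Desjardins family on the three dimensional torus, where the bulk viscosity vanishes. The solutions satisfy the energy inequality. The main tool is a regularization of the mass equation which confines the density and is dissipative for both the energy and the Bresch-Desjardins entropy.
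\end{abstract}

\maketitle

\section{Introduction}

For general large data, the theory of compressible flows with degenerate viscosity has so far been confined to domains without walls and to fluids with positive bulk viscosity. The purpose of this paper is to go beyond each of these restrictions. We consider
\begin{equation}\label{NS}
\begin{split}
&\rho_t+\Dv(\rho\u)=0,\\
&(\rho\u)_t+\Dv(\rho\u\otimes\u)+\nabla P-\Dv\bS=0,
\end{split}
\end{equation}
with initial data
\begin{equation}\label{data}
\rho|_{t=0}=\rho_0,\qquad \rho\u|_{t=0}=\rho_0\u_0 .
\end{equation}
Here $P=\rho^\gamma$ with $\gamma>1$, and the stress obeys the Bresch-Desjardins (BD) relation:
\begin{equation}\label{stress}
\bS=2\mu(\rho)\bD\u+\lambda(\rho)\Dv\u\,\bI,\qquad \lambda=2(\rho\mu'-\mu).
\end{equation}
We write $(\nabla\u)_{ik}=\partial_ku_i$. The symmetric and antisymmetric parts of $\nabla\u$ are $\bD\u$ and $\bA\u$, and $\bD^0\u$ is the trace-free part of $\bD\u$.

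The domain $\O$ is either $\mathbb T^d$ or a smooth, bounded, connected open subset of $\R^d$, $d\ge2$. In the second case we impose Navier's condition
\begin{equation}\label{BC}
\u\cdot\n=0,\qquad (\bS\n)_{\rm tan}+\mu(\rho)\bK\u=0\quad\text{on }\dO,
\end{equation}
where $\n$ is the outer normal and $\bK(x)$ is a smooth, symmetric, positive definite operator on the tangent space. A constant slip length $\ell>0$ corresponds to $\bK=\ell^{-1}\bI$. On the torus all boundary terms are to be omitted.

\vskip0.3cm
For constant viscosities, weak solutions with large data were obtained by Lions \cite{Lions} and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}, and their theory allows walls. The degenerate theory rests on a different estimate, the entropy discovered by Bresch, Desjardins and Lin \cite{BDL,BD,BD04}. Mellet and Vasseur \cite{MV} combined it with a logarithmic bound on the velocity to prove stability. Existence for linear $\mu$ was then proved by Vasseur and Yu \cite{VY} on the torus, for $\gamma>1$ if $d=2$ and $1<\gamma<3$ if $d=3$. It was obtained independently by Li and Xin \cite{LX}, who also treated the whole space and some power laws.

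Lacroix-Violet and Vasseur \cite{LV} reached all $\gamma>1$ by renormalizing the velocity. Bresch, Vasseur and Yu \cite{BVY} treated nonlinear viscosities on $\mathbb T^3$, including $\mu=\rho^\alpha$ for $2/3<\alpha<4$, by means of the $\kappa$-entropy of \cite{BDZ}. The upper bound on $\alpha$ was lifted by Alazard and Bresch \cite[Appendix A]{AB}.

\vskip0.3cm
Much less is known in bounded domains. Bresch, Desjardins and G\'erard-Varet \cite{BDG} need a drag force, together with constraints on the density at the wall or on the curvature. The results without drag that we know of assume symmetry: see Guo, Jiu and Xin \cite{GJX} for weak solutions, and Huang, Lei and Meng \cite{HLM} and the references there for classical ones.

\vskip0.3cm
The two obstacles can be read from the a priori estimates. The energy inequality is
\begin{equation}\label{energy}
E(t)+\int_0^t\cD\,d\tau\le E_0,
\end{equation}
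where
$$E=\int_\O\Big(\frac12\rho|\u|^2+\frac{\rho^\gamma}{\gamma-1}\Big),\qquad
\cD=\int_\O\bS:\nabla\u+\int_\dO\mu\,\bK\u\cdot\u,$$
and $E_0$ is the energy of the data. We have
\begin{equation}\label{diss}
\bS:\nabla\u=2\mu|\bD^0\u|^2+\zeta(\Dv\u)^2,\qquad \zeta=2\Big(\rho\mu'-\frac{d-1}{d}\mu\Big).
\end{equation}
The bulk viscosity $\zeta$ vanishes identically exactly when $\mu$ is a multiple of $\rho^{1-1/d}$. This is the only BD law which obeys Stokes' hypothesis. For $d=3$ and $\gamma=5/3$ it is the isentropic viscosity law of a monatomic gas of Maxwell molecules. In this case \eqref{diss} gives no information on $\Dv\u$.

To write the BD entropy, set
\begin{equation}\label{zw}
z(\rho)=\int_0^\rho\frac{\mu'(r)}{\sqrt r}\,dr,\qquad s'(\rho)=\frac{\mu'(\rho)}\rho,\qquad \w=2\nabla s(\rho),\qquad \v=\u+\w,
\end{equation}
so that $\sqrt\rho\,\w=2\nabla z(\rho)$, and let
$$F=\int_\O\Big(\frac12|\sqrt\rho\,\u+2\nabla z(\rho)|^2+\frac{\rho^\gamma}{\gamma-1}\Big).$$
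Let $\bW\xi=(\xi\cdot\nabla)\n$ be the shape operator of $\dO$, and put $\bB=\bK-2\bW$. Smooth solutions satisfy
\begin{equation}\label{formalBD}
\frac{dF}{dt}+\int_\O\big(2\mu|\bA\u|^2+\nabla P\cdot\w\big)=-\int_\dO\mu\,\bB\u\cdot\v .
\end{equation}
This does not control $\Dv\u$ either. Moreover, the right side contains the trace of $\nabla\rho$, which is not bounded by the left side. The term is absent when $\bB=0$. By this we mean that either $\O=\mathbb T^d$, or $\O$ is uniformly convex and $\bK=2\bW$. For $d=3$ the latter is the slip condition $\u\cdot\n=0$, $\operatorname{curl}\u\times\n=0$.

\vskip0.3cm
We assume that $\mu\in C^1((0,\infty))$ is positive and that
\begin{equation}\label{mu}
\alpha_1\mu\le\rho\mu'\le\alpha_2\mu,\qquad 1-\frac1d\le\alpha_1\le1\le\alpha_2<\infty ,
\end{equation}
and we set $\mu(0)=\lambda(0)=0$. We also assume one of the following, with positive constants $c$ and $C$.
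\begin{itemize}
\item[(a)] $\bB$ is arbitrary, $\alpha_1>1-\frac1d$, $\ c\rho^{2\gamma}\le\mu\le C\rho$ for $\rho\le1$, and $\mu=o(\rho^{(\gamma+1)/2})$ as $\rho\to\infty$.
\item[(b)] $\bB=0$, $\alpha_1>1-\frac1d$, and $\mu\ge c\rho^{2\gamma}$ for $\rho\le1$.
\item[(c)] $\bB=0$, $d\ge3$, and $\mu\ge c\rho$ for $\rho\le1$.
\end{itemize}
In each case $\alpha_1>1/2$, so $z$ is well defined. The data are only required to make $E$ and $F$ finite:
\begin{equation}\label{init}
0\le\rho_0\in L^\gamma(\O),\qquad z(\rho_0)\in H^1(\O),\qquad \sqrt{\rho_0}\,\u_0\in L^2(\O).
\end{equation}

Let $Q=(0,T)\times\O$, $\Gamma=(0,T)\times\dO$ and $\jb\xi=(1+|\xi|^2)^{1/2}$. Velocities, their gradients and all dissipation densities are set equal to zero on the vacuum. We call $(\rho,\u)$ a \emph{weak solution} of \eqref{NS}--\eqref{BC} if the following hold.
\begin{itemize}
\item $0\le\rho\in C([0,T];L^1)\cap L^\infty(0,T;L^\gamma)$, $z(\rho)\in L^\infty(0,T;H^1)$ and $\sqrt\rho\,\u\in L^\infty(0,T;L^2)$. The trace of $\mu(\rho)\in L^\infty(0,T;W^{1,1})$ then defines $\rho$ on $\Gamma$.
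\item There are a measurable matrix field $\nabla\u$ on $Q$ and a measurable tangent field $\u$ on $\Gamma$ with the following property. For each $f\in C_c^1((0,\infty))$, the function $f(\rho)\u$ lies in $L^1(0,T;W^{1,1})$, its trace is $f(\rho)\u$, and
\begin{equation}\label{product}
\nabla(f(\rho)\u)=f(\rho)\nabla\u+\u\otimes\nabla f(\rho).
\end{equation}
\item With $\bS$ given by \eqref{stress}, $\cD\in L^1(0,T)$.
\item For all $\varphi$ and $\psi$, smooth on $\overline Q$ and vanishing at $t=T$, with $\psi\cdot\n=0$ on $\Gamma$,
\begin{equation}\label{wmass}
\int_\O\rho_0\varphi(0)+\iint_Q\rho(\varphi_t+\u\cdot\nabla\varphi)=0,
\end{equation}
\begin{equation}\label{wmom}
\begin{split}
\int_\O\rho_0\u_0\cdot\psi(0)&+\iint_Q\big(\rho\u\cdot(\psi_t+\u\cdot\nabla\psi)+P\Dv\psi-\bS:\nabla\psi\big)\\
&=\iint_\Gamma\mu\,\bK\u\cdot\psi .
\end{split}
\end{equation}
\end{itemize}

\begin{Remark}
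Take $f=\chi\mu$ in \eqref{product}, with cut-offs $\chi\to1$ such that $|\rho\chi'|\le C$. If $\sqrt\mu\,\nabla\u\in L^2(Q)$, dominated convergence gives $\mu\nabla\u=\nabla(\mu\u)-\sqrt\rho\,\u\otimes\nabla z(\rho)$. This is how the viscous term is defined in \cite{LX,BVY}. The same argument applies to $\lambda\Dv\u$ if $\mu\in C^2$ and $|\rho\mu''|\le C\mu'$. When $\zeta=0$ it applies to the symmetric trace-free part of \eqref{product}, which is all that enters $\bS$.
\end{Remark}

Our first result is the general existence theorem.

\begin{Theorem}\label{main}
Let $d\ge2$, $\gamma>1$ and $T>0$. Assume \eqref{mu}, \eqref{init} and one of {\rm(a), (b), (c)}. Then \eqref{NS}--\eqref{BC} has a weak solution which satisfies the energy inequality \eqref{energy} for almost every $t$, and
$$\sqrt\mu\,\bA\u,\qquad \sqrt{P'/\mu'}\,\nabla z(\rho),\qquad \sqrt\mu\,\nabla\u/\jb\u\qquad\text{belong to }L^2(Q).$$
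In cases {\rm(a)} and {\rm(b)}, $\sqrt\mu\,\nabla\u\in L^2(Q)$. In cases {\rm(b)} and {\rm(c)}, for almost every $t$,
\begin{equation}\label{BDineq}
F(t)+2\int_0^t\!\!\int_\O\Big(\mu|\bA\u|^2+\frac{P'}{\mu'}|\nabla z(\rho)|^2\Big)\le F_0,
\end{equation}
where $F_0$ is the BD entropy of the data.
\end{Theorem}

\begin{Remark}
For $\mu=\rho^\alpha$ the theorem covers $1\le\alpha<(\gamma+1)/2$ in every smooth bounded domain. When $\bB=0$ it covers $1-1/d\le\alpha\le2\gamma$, except for $\alpha=1/2$ with $d=2$. To our knowledge the statements for bounded domains are new, and the endpoint $\alpha=2/3$ is new even on $\mathbb T^3$. No condition on $\mu''$ is needed, and in cases (b) and (c) the energy and BD inequalities hold separately.

The statements of \cite{BVY,AB} on $\mathbb T^3$ contain no lower bound on $\mu$ in terms of $\gamma$, and we do not recover them for $\alpha>2\gamma$. We do not treat the no-slip condition, or viscosities which violate \eqref{stress}.
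\end{Remark}

The system of \cite{VY} is $\mu=\rho/2$. For $d=\gamma=2$ it is the viscous shallow water model. Our second result contains the existence theorem of \cite{VY}, including its logarithmic bound.

\begin{Theorem}\label{linear}
Let $\mu=\nu\rho$ with $\nu>0$, let $\O$ and $\bK$ be arbitrary as above, and assume \eqref{init}. For all $d\ge2$, $\gamma>1$ and $T>0$ there is a weak solution of \eqref{NS}--\eqref{BC} which satisfies \eqref{energy}, with $\sqrt\rho\,\nabla\u$ and $\nabla\rho^{\gamma/2}$ in $L^2(Q)$. If moreover $(d-2)\gamma<d$ and $\rho_0(1+|\u_0|^2)\ln(1+|\u_0|^2)\in L^1(\O)$, then
$$\rho(1+|\u|^2)\ln(1+|\u|^2)\in L^\infty(0,T;L^1(\O)).$$
\end{Theorem}

The proof starts by adding to the mass equation the source
$$G=\theta(\rho)\sqrt\rho\,\Dv(\sqrt\rho\,\v).$$
For any $\theta\ge0$, this produces a square of the good sign in the BD identity. We take $\theta$ small at ordinary densities and equal to one at extreme densities. There $G$ cancels $\rho\Dv\u$, so the maximum principle bounds $\rho$ from above and below. No capillarity or cold pressure is needed. This system is solved in Section 2.

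Section 3 contains the uniform estimates. The boundary term in \eqref{formalBD} involves only tangential derivatives of $\rho$, and we turn it into an interior integral of Jacobians. In case (c), a weighted inequality recovers $\Dv\u$ at the price of one power of $\jb\u$. A logarithmic truncation of the velocity can afford exactly this loss. We remove the regularization in Section 4 and the truncation in Section 5. Theorem \ref{linear} is proved in Section 6.

Several ingredients are borrowed. The non-conservative diffusion $\eps\sqrt\rho\,\Delta z(\rho)$, which is one part of $G$, is due to Li and Xin \cite{LX}. The cubic damping and the use of nonlinear functions of $\u$ at the level of weak solutions come from \cite{VY}. Passing to the limit in a truncated momentum equation, with a remainder controlled by the second derivatives of the truncation, is the method of \cite{LV}, also used in \cite{BVY}.

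\section{Approximation of the Navier-Stokes equations}

Let $V=\{\phi\in H^1(\O)^d:\phi\cdot\n=0\text{ on }\dO\}$. Smooth tangent fields are dense in $V$ and in $V\cap L^4$. We write $\|\cdot\|_p$ for the norm of $L^p(\O)$. The following classical identity will be used three times.

\begin{Lemma}\label{null}
For $f\in L^\infty\cap W^{1,4}(\O)$, $\u\in V$ and $\phi\in V\cap L^4$,
$$\int_\O\nabla f\cdot(\phi\Dv\u-\phi\cdot\nabla\u)=\int_\O f(\nabla^T\u:\nabla\phi-\Dv\u\Dv\phi)+\int_\dO f\,\bW\u\cdot\phi .$$
\end{Lemma}

\begin{proof}
By density we may take $\u$ and $\phi$ smooth. The field $\phi\Dv\u-\phi\cdot\nabla\u$ has divergence $\Dv\u\Dv\phi-\nabla^T\u:\nabla\phi$. Its normal component is $\bW\u\cdot\phi$, as one sees by differentiating $\u\cdot\n=0$ along $\phi$.
\end{proof}

Since $2|\bD^0\u|^2=|\nabla\u|^2+\nabla^T\u:\nabla\u-\frac2d(\Dv\u)^2$, the choice $f=1$, $\phi=\u$ gives
\begin{equation}\label{korn}
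\|\nabla\u\|_2^2\le2\|\bD^0\u\|_2^2+C\|\u\|_{L^2(\dO)}^2 .
\end{equation}
By the Gagliardo-Nirenberg inequality and elliptic regularity, we also have
\begin{equation}\label{GN}
\|\nabla g\|_4^2\le C\|g\|_\infty\|\Delta g\|_2\qquad\text{for }g\in H^2\cap L^\infty\text{ with }\partial_\n g=0 .
\end{equation}

We now regularize the constitutive laws. For an integer $j\ge2$ and a smooth probability density $\omega$ supported in $[-1,1]$, put
$$\mu_j(\rho)=\int\mu(e^{y/j}\rho)\omega(y)\,dy+\frac\rho j,\qquad P_j(\rho)=(\rho^\gamma-j^{-\gamma})_+,$$
and $H_j(\rho)=\rho\int_0^\rho P_j(r)r^{-2}dr$. Define $\lambda_j,\zeta_j,s_j,z_j$ from $\mu_j$. The function $\mu_j$ is smooth on $(0,\infty)$, and $\mu_j'\ge1/j$. It satisfies \eqref{mu}, and whichever of (a), (b), (c) is assumed, uniformly in $j$. The functions $\mu_j,z_j,H_j$ converge to $\mu,z,\rho^\gamma/(\gamma-1)$ locally uniformly on $[0,\infty)$, and $\mu_j'\to\mu'$ locally uniformly on $(0,\infty)$. Moreover $\rho^\gamma\le C(1+H_j(\rho))$.

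Choose $r_j\in(0,1)$ tending to zero so slowly that $\sup_{[r_j,1/r_j]}|\mu_j'/\mu'-1|\to0$. Define
$$\rho_{0,j}=\min\{\max\{\rho_0,r_j\},1/r_j\},\qquad \sqrt{\rho_{0,j}}\,\u_{0,j}=\sqrt{\rho_0}\,\u_0 .$$
Then $\rho_{0,j}\in H^1$ and $\u_{0,j}\in L^2$. By dominated convergence,
\begin{equation}\label{dataconv}
\begin{gathered}
\rho_{0,j}\to\rho_0\text{ in }L^\gamma,\qquad \nabla z_j(\rho_{0,j})\to\nabla z(\rho_0)\text{ in }L^2,\\
\rho_{0,j}\Phi(\u_{0,j})\to\rho_0\Phi(\u_0)\text{ in }L^1,
\end{gathered}
\end{equation}
for every continuous $\Phi$ of at most quadratic growth.

\emph{Until the end of Section 3 we drop the index $j$ from $\mu,\lambda,\zeta,s,z,P,H$.} The quantities $\bS,\w,\v,\cD$ are formed with these regularized laws.

Let $0<2\eps<\min\{1/j,r_j\}$. Fix a smooth function $\theta$, nondecreasing on $[2\eps,\infty)$, such that
$$\theta=\eps\text{ on }[2\eps,1/(2\eps)],\qquad \eps\le\theta<1\text{ on }(\eps,1/\eps),\qquad\theta=1\text{ elsewhere}.$$
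For $\delta>0$ the approximate system is
\begin{equation}\label{app}
\begin{split}
&\rho_t+\Dv(\rho\u)=G,\qquad G=\theta(\rho)\sqrt\rho\,q,\qquad q=\Dv(\sqrt\rho\,\v),\\
&\rho\dot\u+\tfrac12G\u+\nabla P-\Dv\bS+\delta|\u|^2\u=0,
\end{split}
\end{equation}
with \eqref{BC}, $\partial_\n\rho=0$ and the data $(\rho_{0,j},\u_{0,j})$. A dot stands for $\partial_t+\u\cdot\nabla$. Written out, the first equation is
\begin{equation}\label{rhoeq}
\rho_t+(1-\tfrac\theta2)\u\cdot\nabla\rho+(1-\theta)\rho\Dv\u=2\theta\sqrt\rho\,\Delta z(\rho).
\end{equation}

The potential energy has to be adapted to \eqref{rhoeq}. On $(\eps,1/\eps)$ define $m$ and $H^\eps$ by
$$m'=\frac{1-\theta/2}{(1-\theta)\rho}\,m+P',\qquad (H^\eps)'=\frac m{(1-\theta)\rho},\qquad m=H^\eps=0\text{ on }(\eps,1/j].$$
Then $m\ge0$ and $(m/\rho)'\ge P'/\rho=H''$. Since $\theta$ is nondecreasing where $m\ne0$, it follows that
\begin{equation}\label{Heps}
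H^\eps\ge H,\qquad\text{and}\qquad\theta\sqrt\rho\,(H^\eps)'=\frac\theta{1-\theta}\sqrt\rho\,\frac m\rho\quad\text{is nondecreasing}.
\end{equation}
For fixed $j$, $H^\eps\to H$ locally uniformly on $(0,\infty)$ as $\eps\to0$.

We look for a density with
\begin{equation}\label{rhoreg}
\begin{gathered}
\eps\le\rho\le1/\eps,\qquad\rho\in H^1(0,T;L^2)\cap L^2(0,T;H^2),\\
\nabla\rho\in L^4(Q),\qquad\partial_\n\rho=0,
\end{gathered}
\end{equation}
and for a velocity in $\cY$, where
$$\cX=L^2(0,T;V)\cap L^4(Q),\qquad\cY=\{U\in\cX:U_t\in\cX'\}.$$
Reflection and mollification in time show, as usual, that $C^1([0,T];V\cap L^4)$ is dense in $\cY$ and that $\cY\subset C([0,T];L^2)$. Under \eqref{rhoreg}, multiplication by a smooth function of $\rho$ is bounded on $\cX$, because $\nabla\rho\in L^4(Q)$. It is also bounded on $\cY$, because $\rho_t\in L^2(Q)$. The momentum equation and \eqref{BC} are understood as
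\begin{equation}\label{appmom}
\langle\dot\u,\rho\phi\rangle+\int_\O\big(\tfrac12G\u+\nabla P+\delta|\u|^2\u\big)\cdot\phi+\int_\O\bS:\nabla\phi+\int_\dO\mu\,\bK\u\cdot\phi=0
\end{equation}
for all $\phi\in\cX$ and almost every $t$.

\begin{Proposition}\label{exist}
System \eqref{app} has a solution with \eqref{rhoreg} and $\u\in\cY$. For all $t\in[0,T]$ it satisfies
\begin{equation}\label{potential}
\int_\O H(\rho(t))\le\int_\O H^\eps(\rho_{0,j})+\int_0^t\!\!\int_\O\u\cdot\nabla P .
\end{equation}
\end{Proposition}

\begin{proof}
Constants in this proof may depend on $j,\eps,\delta$. We take $z$ as the unknown and set $\rho=R(z)$. Here $R:\R\to[\eps/2,2/\eps]$ is smooth, nondecreasing, constant near $\pm\infty$, and inverts $\rho\mapsto z(\rho)$ on $I=[z(\eps),z(1/\eps)]$. As long as $z\in I$, equation \eqref{rhoeq} is equivalent to
\begin{equation}\label{zeq}
z_t+c(z)\u\cdot\nabla z+b(z)\Dv\u=a(z)\Delta z,
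\end{equation}
where $a=2\theta\mu'$, $b=(1-\theta)\sqrt\rho\,\mu'$ and $c=1-\theta/2$ are evaluated at $R(z)$. These coefficients are bounded and Lipschitz on $\R$, $\inf a>0$, and $b=0$ outside $I$.

\emph{Step 1: Galerkin approximation.} Let $X_N$ be increasing finite dimensional spaces of smooth tangent fields whose union is dense in $V\cap L^4$. We seek $\u(t)\in X_N$, and $z(t)$ in the span of the first $M$ Neumann eigenfunctions of the Laplacian. We project \eqref{zeq} on this span and impose \eqref{appmom} for $\phi\in X_N$, with $G$ \emph{defined} as $\rho_t+\Dv(\rho\u)$. The data are projected in $L^2$. This is a system of ordinary differential equations. The choice $\phi=\u$ gives
$$\frac d{dt}\int_\O\frac12\rho|\u|^2+\cD+\delta\|\u\|_4^4=\int_\O P\Dv\u .$$
Since $P(R(z))$ is bounded, \eqref{korn} shows that
\begin{equation}\label{galbound}
\u\text{ is bounded in }L^\infty(0,T;L^2)\cap\cX,\text{ uniformly in }M\text{ and }N.
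\end{equation}
For fixed $N$, $\u$ is then bounded in $L^\infty(0,T;W^{1,\infty})$. Testing \eqref{zeq} by $z-\Delta z$ bounds $z$ in $L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$. The equations then bound $z_t$ in $L^2(Q)$ and $\u_t$ in $L^2(0,T;X_N)$. So the solution exists on $[0,T]$. As $M\to\infty$, a subsequence converges, uniformly for $\u$, and strongly in $L^2(0,T;H^1)$ for $z$ by the Aubin-Lions lemma. The limit solves \eqref{zeq} almost everywhere, and \eqref{appmom} for $\phi\in X_N$.

\emph{Step 2: confinement.} The function $y=\int_0^zdr/a(r)$ satisfies
$$y_t+c\,\u\cdot\nabla y+\frac ba\Dv\u=\Dv(a\nabla y),\qquad\partial_\n y=0 .$$
As a function of $y$, $b/a$ is Lipschitz and vanishes outside the image $[y_-,y_+]$ of $I$. Let $L$ be its Lipschitz constant times $\|\Dv\u\|_{L^\infty(Q)}$. Choose $\sigma>0$ with $y(0)\le y_+-\sigma$, and put $\bar y(t)=y_+-\sigma e^{-Lt}$. Where $y>\bar y$ we have $|(b/a)\Dv\u|\le L\sigma e^{-Lt}=\bar y'$. Testing by $(y-\bar y)_+$ and integrating the transport term by parts, we get
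$$\frac d{dt}\|(y-\bar y)_+\|_2^2\le\|\Dv\u\|_\infty\|(y-\bar y)_+\|_2^2 .$$
Hence $y\le\bar y$. The lower bound is proved in the same way. Thus $\rho$ stays in a compact subset of $(\eps,1/\eps)$, and \eqref{rhoeq} holds. Multiplying it by $(H^\eps)'(\rho)$ gives
$$\partial_tH^\eps+\Dv(m\u)-\u\cdot\nabla P=2\theta\sqrt\rho\,(H^\eps)'\Delta z .$$
By \eqref{Heps} the right side has a nonpositive integral, and \eqref{potential} follows for each $N$.

\emph{Step 3: the limit $N\to\infty$.} Now $z$ is bounded uniformly in $N$, so \eqref{GN} gives
$$\int_\O|\u||\nabla z||\Delta z|\le C\|\u\|_4\|\Delta z\|_2^{3/2}\le\tfrac12(\inf a)\|\Delta z\|_2^2+C\|\u\|_4^4 .$$
Test \eqref{zeq} by $-\Delta z$ and use \eqref{galbound}. We find that the norms in \eqref{rhoreg}, and hence $\|G\|_{L^2(Q)}$, are bounded uniformly in $N$. Along a subsequence, $\rho_N\to\rho$ in $L^2(0,T;H^1)\cap C([0,T];L^2)$ and $\u_N\rightharpoonup\u$ in $\cX$. The inertial terms in \eqref{appmom} can be written as
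\begin{equation}\label{cons}
\int_\O(\rho\dot\u+\tfrac12G\u)\cdot\phi=\frac d{dt}\int_\O\rho\u\cdot\phi-\int_\O\big(\rho\u\otimes\u:\nabla\phi+\tfrac12G\u\cdot\phi\big).
\end{equation}
So for fixed $\phi\in\bigcup X_N$, the derivative of $\int\rho_N\u_N\cdot\phi$ is bounded in $L^{4/3}(0,T)$. Therefore $\rho_N\u_N\to\rho\u$ in $C([0,T];L^2_{\rm weak})$, and hence strongly in $L^2(0,T;(H^1)')$. It follows that $\iint\rho_N|\u_N|^2\to\iint\rho|\u|^2$. Thus $\u_N\to\u$ in $L^2(Q)$, and in $L^r(Q)$ for all $r<4$.

This suffices to pass to the limit in \eqref{rhoeq}, in \eqref{potential}, and in \eqref{appmom} written with \eqref{cons}. In the limit, $\rho\u\otimes\u\in L^2(Q)$, while $G\u$ and $|\u|^2\u$ lie in $L^{4/3}(Q)$. Hence $\rho\u\in\cY$. So $\u\in\cY$, and \eqref{appmom} holds for all $\phi\in\cX$.
\end{proof}

We call $\Phi(t,x,\xi)$ \emph{admissible} in two cases:
\begin{itemize}
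\item $\Phi=\Psi(|\xi|^2)$, with $\Psi$ smooth and affine near infinity;
\item $\Phi=\chi(|\xi|^2)\,\xi\cdot\psi(t,x)$, with $\chi\in C_c^\infty([0,\infty))$ and $\psi$ smooth and tangent on $\Gamma$.
\end{itemize}
In both cases $\Phi_\xi$ is tangent to $\dO$ whenever $\xi$ is, and $U\mapsto\Phi_\xi(U)$ is continuous on $\cX$.

\begin{Lemma}\label{chainlemma}
For the solution of Proposition \ref{exist}, any $U\in\cY$ and any admissible $\Phi$,
\begin{equation}\label{chain}
\frac d{dt}\int_\O\rho\Phi(U)=\langle\dot U,\rho\Phi_\xi(U)\rangle+\int_\O\big(\rho\Phi_t+\rho\u\cdot\nabla_x\Phi+G\Phi\big)(U)\quad\text{in }L^1(0,T).
\end{equation}
\end{Lemma}

\begin{proof}
For $U\in C^1([0,T];V\cap L^4)$, differentiate, insert $\rho_t=G-\Dv(\rho\u)$ and integrate by parts. Since $G\in L^2(Q)$ and $\u\in L^4(Q)$, each term of the time-integrated identity is continuous in $U\in\cY$.
\end{proof}

\section{Approximation of the Bresch-Desjardins entropy}

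We fix $\eps=\eps_j$ so small that
\begin{equation}\label{epsj}
\int_\O H^\eps(\rho_{0,j})\le\int_\O H(\rho_{0,j})+\frac1j,\qquad\eps+\eps^{\gamma-1}\le j^{-2}.
\end{equation}
Below, $C$ is independent of $j$ and $\delta$, and $C_j$ is independent of $\delta$. The symbol $o(1)$ denotes a quantity which depends only on $j$ and the data, and tends to zero as $j\to\infty$.

Take $U=\u$ and $\Phi=|\xi|^2/2$ in \eqref{chain}, and $\phi=\u$ in \eqref{appmom}. The terms with $G$ cancel. Adding \eqref{potential} and using \eqref{dataconv}, we obtain
\begin{equation}\label{appenergy}
\int_\O\Big(\frac12\rho|\u|^2+H(\rho)\Big)(t)+\int_0^t\big(\cD+\delta\|\u\|_4^4\big)\le E_0+o(1).
\end{equation}
The next identity explains the choice of $G$.

\begin{Lemma}\label{BDlemma}
We have $\v\in\cY$ and
\begin{equation*}
\begin{split}
\frac d{dt}\int_\O\frac12\rho|\v|^2&+\int_\O\big(2\mu|\bA\u|^2+2\theta\mu'q^2+\nabla P\cdot\v+\delta|\u|^2\u\cdot\v\big)\\
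&=-\int_\dO\mu\,\bB\u\cdot\v .
\end{split}
\end{equation*}
\end{Lemma}

\begin{proof}
By \eqref{rhoreg}, $\w\in\cX$ and $s_t\in L^2(Q)$. Also $\langle\w_t,\phi\rangle=-2\int s_t\Dv\phi$ for $\phi\in V$. So $\w$ and $\v$ belong to $\cY$. The mass equation gives
$$s_t=-\u\cdot\nabla s-\mu'\Dv\u+s'G .$$
We insert this in $\langle\w_t,\rho\v\rangle$ and integrate $2(\u\cdot\nabla s)\Dv(\rho\v)$ by parts. This is allowed because $\u\cdot\nabla s\in L^2\cap W^{1,4/3}$ and $\rho\v\in V\cap L^4$ for almost every $t$. The term containing $\nabla^2s$ cancels with $\int\rho(\u\cdot\nabla\w)\cdot\v$. Since $\rho\nabla s=\nabla\mu$, we are left with
$$\langle\dot\w,\rho\v\rangle=2\int_\O\Big(\nabla\mu\cdot(\v\Dv\u-\v\cdot\nabla\u)+\rho\mu'\Dv\u\Dv\v-s'G\Dv(\rho\v)\Big).$$
By Lemma \ref{null} with $f=\mu$, and by \eqref{stress}, this equals
$$\int_\O\big(2\mu\nabla^T\u:\nabla\v+\lambda\Dv\u\Dv\v\big)+2\int_\dO\mu\,\bW\u\cdot\v-\int_\O G\,(2\mu'\Dv\v+\w\cdot\v).$$
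Now use \eqref{appmom} with $\phi=\v$, and \eqref{chain} with $U=\v$ and $\Phi=|\xi|^2/2$. The viscous terms add up to $-2\mu\bA\u:\nabla\v=-2\mu|\bA\u|^2$, since $\nabla\w$ is symmetric. The boundary terms add up to $-\mu\bB\u\cdot\v$. The coefficient of $G$ is
$$\tfrac12|\v|^2-\tfrac12\u\cdot\v-2\mu'\Dv\v-\w\cdot\v=-2\mu'\Dv\v-\tfrac12\w\cdot\v=-\frac{2\mu'}{\sqrt\rho}\,q .$$
As $G=\theta\sqrt\rho\,q$, the lemma follows.
\end{proof}

We next dispose of the damping.

\begin{Lemma}\label{damping}
There is $\delta_j\in(0,j^{-2}]$ such that, for $\delta=\delta_j$ and all $t\le T$,
$$\delta\int_0^t\!\!\int_\O|\u|^3|\w|\le\frac1j\Big(1+\int_0^t\!\!\int_\O\theta\mu'q^2\Big).$$
\end{Lemma}

\begin{proof}
By the definition of $q$,
$$4\mu'\Delta z=2\mu'(q-\sqrt\rho\Dv\u)-\u\cdot\nabla z .$$
We multiply by $\Delta z$ and integrate. Since $\u\cdot\n=\partial_\n z=0$, \eqref{GN} gives
$$\Big|\int_\O(\u\cdot\nabla z)\Delta z\Big|=\Big|\int_\O\Big(\frac12|\nabla z|^2\Dv\u-\nabla\u:\nabla z\otimes\nabla z\Big)\Big|\le C_j\|\nabla\u\|_2\|\Delta z\|_2 .$$
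Hence $\|\w\|_4^4\le C_j\|\Delta z\|_2^2\le C_j(\|q\|_2^2+\|\nabla\u\|_2^2)$. By \eqref{korn} and \eqref{appenergy}, $\|\nabla\u\|_{L^2(Q)}\le C_j$. H\"older's inequality and \eqref{appenergy} now give
$$\delta\int_0^t\!\!\int_\O|\u|^3|\w|\le C_j\delta^{1/4}\Big(1+\int_0^t\!\!\int_\O\theta\mu'q^2\Big)^{1/4},$$
and it remains to take $\delta$ small.
\end{proof}

From now on $\delta=\delta_j$. The following lemma handles the wall.

\begin{Lemma}\label{wall}
In case {\rm(a)}, for almost every $t$,
$$\Big|\int_\dO\mu\,\bB\u\cdot\w\Big|\le C\big(\|\sqrt\mu\,\nabla\u\|_2+\|\sqrt\mu\,\u\|_{L^2(\dO)}\big)\big(1+\|\sqrt\mu\,\w\|_2\big).$$
\end{Lemma}

\begin{proof}
Let $Y=\int_0^\rho2\mu(r)\mu'(r)\,dr/r$, so that $\nabla Y=\mu\w$. By \eqref{mu}, $\mu(r)\le\mu(\rho)(r/\rho)^{\alpha_1}$ for $r\le\rho$. As $2\alpha_1>1$, this gives $0\le Y\le C\mu^2/\rho$.

Regard $\bB$ as a symmetric $d\times d$ matrix with $\bB\n=0$, and extend $\bB$ and $\n$ smoothly to $\overline\O$. For $f\in H^1$ and $g\in H^2$ the divergence theorem gives
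$$\int_\dO f\,(n_i\partial_k-n_k\partial_i)g=\int_\O(\partial_if\,\partial_kg-\partial_kf\,\partial_ig).$$
Take $f=u_l$ and $g=n_iB_{kl}Y$, and sum over $i,k,l$. Since $|\n|=1$ and $\bB\n=0$ on $\dO$, the integrand on the left is $\bB\u\cdot\nabla Y+O(Y|\u|)$. Therefore
\begin{equation}\label{wall1}
\Big|\int_\dO\mu\,\bB\u\cdot\w\Big|\le C\int_\O|\nabla\u|(\mu|\w|+Y)+C\int_\dO Y|\u| .
\end{equation}
Put $\tilde Y=Y/\sqrt\mu$. From $\nabla\mu=\rho\w/2$ we get $|\nabla\tilde Y|\le C\sqrt\mu\,|\w|$. By \eqref{appenergy}, $\rho(t)\le C$ on a set of measure at least $|\O|/2$. On this set $\tilde Y\le C\mu^{3/2}/\rho\le C$, by (a). The Poincar\'e and trace inequalities yield
$$\|\tilde Y\|_2+\|\tilde Y\|_{L^2(\dO)}\le C(1+\|\sqrt\mu\,\w\|_2).$$
We conclude by applying the Cauchy-Schwarz inequality in \eqref{wall1}.
\end{proof}

The last lemma replaces the missing bulk viscosity.

\begin{Lemma}\label{bulk}
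If $d\ge3$, then for almost every $t$,
$$\int_\O\mu\frac{|\nabla\u|^2}{\jb\u^2}\le C\int_\O\Big(\mu|\bD^0\u|^2+\mu|\bA\u|^2+\frac{|\nabla\mu|^2}\mu\Big)+C\int_\dO\mu|\u|^2 .$$
\end{Lemma}

\begin{proof}
Write $\nabla\u=h\bI+N$, with $h=\Dv\u/d$ and $N=\bD^0\u+\bA\u$. The map $J(\xi)=\xi/\jb\xi^2$ satisfies
$$|J|\le\frac1{\jb\xi},\qquad|J'|\le\frac C{\jb\xi^2},\qquad\operatorname{tr}J'=\frac d{\jb\xi^2}-\frac{2|\xi|^2}{\jb\xi^4}\ge\frac{d-2}{\jb\xi^2}.$$
The field $\phi=J(\u)$ is tangent, and $\nabla\phi=J'(\u)(h\bI+N)$. Hence
$$\Dv\u\Dv\phi-\nabla^T\u:\nabla\phi\ge\frac{(d-1)(d-2)h^2-C|h||N|-C|N|^2}{\jb\u^2}\ge\frac{h^2}{\jb\u^2}-C|N|^2 .$$
Lemma \ref{null} with $f=\mu$ now gives
$$\int_\O\frac{\mu h^2}{\jb\u^2}\le C\int_\O\mu|N|^2+C\int_\O|\nabla\mu|\frac{|h|+|N|}{\jb\u}+C\int_\dO\mu|\u|^2 ,$$
and Young's inequality finishes the proof.
\end{proof}

We can now collect the uniform estimates. We split the pressure as $P=P^\flat+P^\sharp$, where
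$$P^\flat(\rho)=P(\min\{\rho,1\}),\qquad P^\sharp(\rho)=(\rho^\gamma-1)_+ .$$

\begin{Proposition}\label{bounds}
There is $p_0>1$ such that, uniformly in $j$,
\begin{gather}
\sup_t\int_\O\big(\rho|\u|^2+\rho^\gamma+|\nabla z|^2\big)+\int_0^T\cD+\iint_Q\big(\mu|\bA\u|^2+\nabla P\cdot\w\big)\le C,\label{b1}\\
\iint_Q\Big(\mu\frac{|\nabla\u|^2}{\jb\u^2}+\frac{|\bS|^2+(P^\flat)^2}\mu\Big)\le C,\label{b2}\\
\|\nabla P^\sharp\|_{L^{p_0}(Q)}\le C,\qquad\|G\|_{L^2(0,T;L^1)}+\delta\iint_Q|\u|^3\le Cj^{-1/2}.\label{b3}
\end{gather}
In cases {\rm(a)} and {\rm(b)} we also have $\iint_Q\mu|\nabla\u|^2\le C$.
\end{Proposition}

\begin{proof}
Lemmas \ref{BDlemma} and \ref{damping}, with \eqref{potential} and \eqref{dataconv}, give
\begin{equation}\label{appBD}
\begin{split}
\int_\O\Big(\frac12\rho|\v|^2+H(\rho)\Big)(t)&+\int_0^t\!\!\int_\O\big(2\mu|\bA\u|^2+\nabla P\cdot\w+\theta\mu'q^2\big)\\
&\le F_0+o(1)-\int_0^t\!\!\int_\dO\mu\,\bB\u\cdot\v .
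\end{split}
\end{equation}
Put $\kappa=\mu/\rho$. We have $\nabla P\cdot\w=2P'|\nabla z|^2/\mu'\ge0$, and by \eqref{mu},
\begin{equation}\label{Pw}
\nabla P\cdot\w\ge c\,\rho^{\gamma-1}\kappa^{-1}\rho|\w|^2\quad\text{on }\{\rho>1\}.
\end{equation}
In cases (a) and (b), $\zeta\ge c\mu$, so that
\begin{equation}\label{fullgrad}
\int_\O\mu|\nabla\u|^2\le C\cD+\int_\O\mu|\bA\u|^2 .
\end{equation}

If $\bB=0$, then \eqref{b1} follows at once from \eqref{appenergy} and \eqref{appBD}. In case (a), $\kappa$ is bounded for bounded $\rho$, and $\kappa^2=o(\rho^{\gamma-1})$ at infinity, both uniformly in $j$. So \eqref{Pw} gives, for any $\eta>0$,
$$\mu|\w|^2\le\eta\nabla P\cdot\w+C_\eta\rho|\w|^2 .$$
Since $\bK$ is positive definite, $\int_\dO\mu|\u|^2\le C\cD$. By Lemma \ref{wall} and \eqref{fullgrad},
$$\Big|\int_\dO\mu\,\bB\u\cdot\v\Big|\le\int_\O\Big(\mu|\bA\u|^2+\frac12\nabla P\cdot\w\Big)+C\Big(1+\cD+\int_\O\rho|\w|^2\Big).$$
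Then \eqref{b1} follows from \eqref{appenergy}, \eqref{appBD} and Gronwall's lemma. In all cases we also obtain $\iint_Q\theta\mu'q^2\le C$.

In cases (a) and (b), \eqref{fullgrad} bounds $\iint\mu|\nabla\u|^2$. In case (c) we use Lemma \ref{bulk} and the identity $|\nabla\mu|^2/\mu=\rho|\w|^2/(4\kappa)$. This quantity is at most $C\rho|\w|^2$ for $\rho\le1$, by (c), and at most $C\nabla P\cdot\w$ for $\rho>1$, by \eqref{Pw}. Next, $0\le\zeta\le C\mu$ implies $|\bS|^2\le C\mu\,\bS:\nabla\u$. In all three cases $P^\flat\le\min\{\rho,1\}^\gamma\le C\sqrt\mu$. This proves \eqref{b2}.

For $\rho\ge1$, \eqref{mu} gives $\mu'\ge c\rho^{-1/d}$. So, with $g=(\rho^{(\gamma-1/d)/2}-1)_+$,
$$|\nabla g|^2\le C\,\nabla P\cdot\w,\qquad|\nabla P^\sharp|^2\le C\rho^{\gamma+1/d}\,\nabla P\cdot\w .$$
Thus $g$ is bounded in $L^2(0,T;H^1)\cap L^\infty(0,T;L^r)$, where $r=2\gamma/(\gamma-1/d)$. The Gagliardo-Nirenberg inequality
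\begin{equation}\label{GN2}
\int_\O g^{2+2r/d}\le C\|g\|_{H^1}^2\|g\|_r^{2r/d}
\end{equation}
bounds $\rho$ in $L^{\gamma+(2\gamma-1)/d}(Q)$. This exponent exceeds $\gamma+1/d$, so H\"older's inequality gives the bound on $\nabla P^\sharp$.

Finally, $\mu'\ge1/j$, and $\int\theta\rho\le C(\eps+\eps^{\gamma-1})$ by the definition of $\theta$ and \eqref{b1}. By \eqref{epsj},
$$\|G\|_1^2\le\int_\O\frac{\theta\rho}{\mu'}\int_\O\theta\mu'q^2\le\frac Cj\int_\O\theta\mu'q^2 .$$
Also $\delta\iint|\u|^3\le C\delta^{1/4}\le Cj^{-1/2}$, by \eqref{appenergy}.
\end{proof}

\begin{Remark}
Friction plays a real role in \eqref{b1}. Let $\O$ be the unit disc, $\mu=\rho$ and $\bK=0$. Consider any sequence of smooth positive solutions of \eqref{NS}, \eqref{BC} on $[0,1]$ with bounded energy, whose masses $M$ tend to zero and whose conserved angular momenta $A$ satisfy $A^2\ge M/2$. These conditions are compatible with bounded $F_0$, as the data $\rho_0=l^{-2}$, $\u_0=lx^\perp$ show. Testing $\rho\dot\v+\nabla P=2\Dv(\rho\bA\u)$ by $x$ gives
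$$\frac d{dt}\int_\O\rho\v\cdot x=\int_\O\big(\rho|\u|^2-2\rho\Dv\u-x\cdot\nabla P\big).$$
Here $\int\rho|\u|^2\ge A^2/M\ge1/2$. If $\nabla\sqrt\rho$ stayed bounded in $L^\infty(0,1;L^2)$, the time integrals of all the other terms would tend to zero with $M$. So it is unbounded along any such sequence.
\end{Remark}

\section{Recover the density and the velocity as $j\to\infty$}

We restore the index $j$ and denote the solutions of Section 3 by $(\rho_j,\u_j)$. We abbreviate $\mu_j(\rho_j)$ to $\mu_j$, and likewise for $z_j$, $P_j^\flat$ and $P^\sharp_j$. Subsequences are not relabeled.

\begin{Lemma}\label{density}
Along a subsequence, $\rho_j\to\rho$ in $C([0,T];L^1)$, and almost everywhere in $Q$ and on $\Gamma$. Moreover $z_j\rightharpoonup z(\rho)$ weakly-$*$ in $L^\infty(0,T;H^1)$, and $\mu_j\to\mu(\rho)$ in $L^1(Q)$ and in $L^1(\Gamma)$.
\end{Lemma}

\begin{proof}
For each $l>1$, the functions $\min\{\max\{\rho_j(t),1/l\},l\}$ are bounded in $H^1$, by \eqref{b1}. They differ from $\rho_j(t)$ by at most $C(l^{-1}+l^{1-\gamma})$ in $L^1$. So all the $\rho_j(t)$ lie in one compact subset of $L^1$. By the mass equation and \eqref{b3}, they are equicontinuous in $t$ with values in $C^1(\overline\O)'$. The Arzel\`a-Ascoli theorem gives convergence in $C([0,T];L^1)$, and we may assume convergence almost everywhere.

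Since $\rho_j(t)\le C$ on half of $\O$, Poincar\'e's inequality bounds $z_j$ in $L^\infty(0,T;H^1)$. As $\nabla\mu_j=\sqrt{\rho_j}\,\nabla z_j$, it also bounds $\mu_j$ in $L^\infty(0,T;W^{1,p})$, where $p=2\gamma/(\gamma+1)>1$. The almost everywhere convergence identifies the limits, and by Sobolev's embedding $\mu_j\to\mu(\rho)$ in $L^p(Q)$. The trace inequality
\begin{equation}\label{trace}
\|g\|_{L^p(\dO)}^p\le C\|g\|_p^{p-1}\|g\|_{W^{1,p}}
\end{equation}
gives convergence in $L^p(\Gamma)$, and almost everywhere on $\Gamma$ along a subsequence. The laws $\mu_j(\cdot)$ are increasing and converge to a homeomorphism of $[0,\infty)$. Hence $\rho_j\to\rho$ almost everywhere on $\Gamma$.
\end{proof}

Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $k\ge1$ put
$$\beta_k(\xi)=\chi\Big(\frac{\ln\jb\xi}k\Big)\xi .$$
The map $\beta_k$ has compact support, its Jacobian matrix $\beta_k'$ is symmetric, and
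\begin{equation}\label{beta}
|\beta_k(\xi)|\le|\xi|,\quad|\xi-\beta_k(\xi)|\le Ce^{-k}|\xi|^2,\quad|\beta_k'|\le C,\quad|\beta_k''(\xi)|\le\frac C{k\jb\xi}.
\end{equation}
Let $\psi$ be as in \eqref{wmom}. We use \eqref{chain} with $U=\u_j$ and $\Phi=\psi\cdot\beta_k(\xi)$, and \eqref{appmom} with $\phi=\beta_k'(\u_j)\psi$. After integrating the term $\nabla P_j^\flat\cdot\phi$ by parts, we obtain
\begin{equation}\label{renorm}
\begin{split}
&\int_\O\rho_{0,j}\beta_k(\u_{0,j})\cdot\psi(0)+\iint_Q\rho_j\beta_k(\u_j)\cdot(\psi_t+\u_j\cdot\nabla\psi)\\
&\quad-\iint_Q\Big((\bS_j-P_j^\flat\bI):\beta_k'(\u_j)\nabla\psi+\nabla P_j^\sharp\cdot\beta_k'(\u_j)\psi\Big)\\
&\quad-\iint_\Gamma\mu_j\bK\u_j\cdot\beta_k'(\u_j)\psi=R_{j,k}(\psi).
\end{split}
\end{equation}
The remainder consists of the terms containing $\beta_k''$, $G_j$ or $\delta_j$. It is at most
$$C\|\psi\|_{L^\infty}\iint_Q\Big(\frac1k\,\frac{|\bS_j|+P_j^\flat}{\sqrt{\mu_j}}\,\frac{\sqrt{\mu_j}\,|\nabla\u_j|}{\jb{\u_j}}+C_k|G_j|+\delta_j|\u_j|^3\Big).$$
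By \eqref{b2} and \eqref{b3}, with $C$ independent of $j$ and $k$,
\begin{equation}\label{remainder}
|R_{j,k}(\psi)|\le\Big(\frac Ck+\frac{C_k}{\sqrt j}\Big)\|\psi\|_{L^\infty}.
\end{equation}

\begin{Lemma}\label{velocity}
There are a field $\u$ on $Q$ and a tangent field $\u$ on $\Gamma$ such that, along a subsequence,
$$\rho_j\u_j\to\rho\u\ \text{ in }L^1(Q),\qquad\mu_j\u_j\to\mu(\rho)\u\ \text{ in }L^1(\Gamma),$$
and $\u_j\to\u$ almost everywhere on $\{\rho>0\}$, both in $Q$ and on $\Gamma$.
\end{Lemma}

\begin{proof}
For $f\in C_c^1((0,\infty))$ and fixed $k$, \eqref{b1} and \eqref{b2} show that
\begin{equation}\label{H1}
f(\rho_j)\beta_k(\u_j)\quad\text{is bounded in }L^2(0,T;H^1).
\end{equation}
Let $g_j=\rho_j\beta_k(\u_j)$. Choose $0\le f(\rho)\le\rho$ with $f(\rho)=\rho$ on a large compact set. Then $g_j-f(\rho_j)\beta_k(\u_j)$ is uniformly small in $L^1(Q)$. So the spatial mollifications of $g_j$ approximate $g_j$ in $L^1_{\rm loc}(Q)$, uniformly in $j$. On the other hand, \eqref{renorm} gives
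$$\Big|\iint_Qg_j\cdot\psi_t\Big|\le C_k\big(\|\psi\|_{L^\infty}+\|\nabla\psi\|_{L^\infty}\big)\quad\text{for }\psi\in C_c^\infty(Q).$$
Thus, for a fixed mollifier, the mollified sequence is locally bounded in $BV$ as a function of $(t,x)$. Hence $g_j$ is relatively compact in $L^1_{\rm loc}(Q)$. It is bounded in $L^\gamma(Q)$, so it is relatively compact in $L^1(Q)$.

By \eqref{beta}, $\|\rho_j\u_j-g_j\|_{L^1(Q)}\le Ce^{-k}$. Therefore a subsequence of $\rho_j\u_j$ converges in $L^1(Q)$ and almost everywhere. The limit vanishes on $\{\rho=0\}$, by the Cauchy-Schwarz inequality and \eqref{b1}. We write it as $\rho\u$.

It follows that $f(\rho_j)\beta_k(\u_j)\to f(\rho)\beta_k(\u)$ in $L^2(Q)$. By \eqref{H1} and \eqref{trace} with $p=2$, the traces converge in $L^2(\Gamma)$. Take $f=\chi_l\mu$, where $\chi_l(\rho)=\chi(|\ln\rho|/l)$. Since $\iint_\Gamma\mu_j|\u_j|^2\le C$, Lemma \ref{density} and \eqref{beta} give
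$$\limsup_{j\to\infty}\|\mu_j\u_j-f(\rho_j)\beta_k(\u_j)\|_{L^1(\Gamma)}\le C\Big(\iint_\Gamma(1-\chi_l(\rho))\mu(\rho)\Big)^{1/2}+Ce^{-k}.$$
The right side tends to zero as $k,l\to\infty$. So $\mu_j\u_j$ is a Cauchy sequence in $L^1(\Gamma)$. Its limit is tangent and vanishes where $\rho=0$, and we write it as $\mu(\rho)\u$. A further subsequence converges almost everywhere.
\end{proof}

By Fatou's lemma, $\sqrt\rho\,\u\in L^\infty(0,T;L^2)$ and $\sqrt\mu\,\u\in L^2(\Gamma)$. By \eqref{b2} we may assume that
$$Z_j=\sqrt{\mu_j}\,\nabla\u_j/\jb{\u_j}\rightharpoonup Z\quad\text{in }L^2(Q).$$
We \emph{define} $\nabla\u=\jb\u Z/\sqrt{\mu(\rho)}$ on $\{\rho>0\}$, and $\bS$ by \eqref{stress}. By Egorov's theorem, $\{\rho>0\}$ is, up to a null set, an increasing union of sets $Q_l$ on which $\rho$, $1/\rho$ and $\u$ are bounded and $(\rho_j,\u_j)$ converges uniformly. Then
\begin{equation}\label{egorov}
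\nabla\u_j\rightharpoonup\nabla\u\quad\text{in }L^2(Q_l)\text{ for every }l .
\end{equation}
Together with \eqref{b2}, this gives
\begin{equation}\label{Sconv}
\bS_j/\sqrt{\mu_j}\rightharpoonup\bS/\sqrt{\mu(\rho)}\quad\text{in }L^2(\{\rho>0\}).
\end{equation}

\begin{Lemma}\label{gradient}
For every $f\in C_c^1((0,\infty))$, the function $f(\rho)\u$ lies in $L^1(0,T;W^{1,1})$, satisfies \eqref{product}, and has trace $f(\rho)\u$.
\end{Lemma}

\begin{proof}
We have
$$\nabla\big(f(\rho_j)\beta_k(\u_j)\big)=\frac{f(\rho_j)\jb{\u_j}}{\sqrt{\mu_j}}\beta_k'(\u_j)Z_j+\frac{f'(\rho_j)}{z_j'(\rho_j)}\beta_k(\u_j)\otimes\nabla z_j .$$
For fixed $k$, the coefficients of $Z_j$ and $\nabla z_j$ are bounded and converge almost everywhere. Indeed, at almost every point of the vacuum they vanish for large $j$. Hence
$$\nabla\big(f(\rho)\beta_k(\u)\big)=f(\rho)\beta_k'(\u)\nabla\u+\beta_k(\u)\otimes\nabla f(\rho).$$
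By the proof of Lemma \ref{velocity}, the trace of $f(\rho)\beta_k(\u)$ is the same expression formed with the boundary values of $\rho$ and $\u$. The right side above is dominated by $C_f\sqrt\rho\,\jb\u(|Z|+|\nabla z(\rho)|)\in L^1(Q)$, uniformly in $k$. So $f(\rho)\beta_k(\u)\to f(\rho)\u$ in $L^1(0,T;W^{1,1})$ as $k\to\infty$, and the lemma follows.
\end{proof}

\section{Recover the momentum equation as $k\to\infty$}

In this section we finish the proof of Theorem \ref{main}. The mass equation \eqref{wmass} follows from Lemmas \ref{density} and \ref{velocity}, because $G_j\to0$ in $L^1(Q)$.

Fix $k$ and let $j\to\infty$ in \eqref{renorm}. We take the terms in turn.
\begin{itemize}
\item The initial term converges by \eqref{dataconv}.
\item The functions $\rho_j\beta_k(\u_j)$ and $\rho_j\beta_k(\u_j)\otimes\u_j$ are bounded by $C_k\rho_j$ and converge almost everywhere. So they converge in $L^1(Q)$.
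\item The function $\sqrt{\mu_j}\,\beta_k'(\u_j)$ converges in $L^2(Q)$ to $\sqrt{\mu(\rho)}\,\beta_k'(\u)$, which vanishes on the vacuum. With \eqref{b2} and \eqref{Sconv}, this handles the term containing $\bS_j$.
\item The function $P_j^\flat\beta_k'(\u_j)$ converges boundedly and almost everywhere to $P^\flat\beta_k'(\u)$, where now $P^\flat=\min\{\rho,1\}^\gamma$.
\item By \eqref{b3}, $\nabla P_j^\sharp\rightharpoonup\nabla P^\sharp(\rho)$ in $L^{p_0}(Q)$. In this term we may replace $\beta_k'(\u_j)$ by $\min\{\rho_j,1\}\beta_k'(\u_j)$, which converges boundedly and almost everywhere.
\item The boundary term converges by Lemma \ref{velocity}.
\end{itemize}
By \eqref{remainder} we obtain
\begin{equation*}
\begin{split}
\Big|&\int_\O\rho_0\beta_k(\u_0)\cdot\psi(0)+\iint_Q\rho\beta_k(\u)\cdot(\psi_t+\u\cdot\nabla\psi)-\iint_\Gamma\mu\,\bK\u\cdot\beta_k'(\u)\psi\\
&-\iint_Q\Big((\bS-P^\flat\bI):\beta_k'(\u)\nabla\psi+\nabla P^\sharp\cdot\beta_k'(\u)\psi\Big)\Big|\le\frac Ck\|\psi\|_{L^\infty}.
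\end{split}
\end{equation*}
Now let $k\to\infty$. Then $\beta_k(\u)\to\u$ and $\beta_k'(\u)\to\bI$ pointwise. The functions $\rho|\u|^2$, $\bS$ and $\nabla P^\sharp$ are integrable on $Q$, and $\mu\u$ is integrable on $\Gamma$. By \eqref{beta}, dominated convergence applies to every term. Integrating $\nabla P^\sharp\cdot\psi$ by parts and using $P^\flat+P^\sharp=\rho^\gamma$, we arrive at \eqref{wmom}.

\vskip0.3cm
It remains to prove the inequalities. Each interior dissipation density is a nonnegative quadratic form in $\nabla\u_j$ or $\nabla z_j$, and its coefficients converge uniformly on $Q_l$. By \eqref{egorov} and Lemma \ref{density}, its integral over $Q_l\cap((0,t)\times\O)$ is lower semicontinuous. We then let $l\to\infty$. Fatou's lemma applies to the boundary dissipation and, for almost every $t$, to the energy. So \eqref{appenergy} yields \eqref{energy}, and Proposition \ref{bounds} yields the $L^2$ bounds stated in the theorem.

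Finally, for almost every $t$,
$$(\sqrt{\rho_j}\,\u_j+2\nabla z_j)(t)\rightharpoonup(\sqrt\rho\,\u+2\nabla z(\rho))(t)\quad\text{in }L^2(\{\rho(t)>0\}),$$
and the function on the right vanishes almost everywhere on $\{\rho(t)=0\}$. When $\bB=0$, \eqref{appBD} therefore gives \eqref{BDineq}. Together with Lemma \ref{gradient}, this proves Theorem \ref{main}. \qed

\section{Recover the Mellet-Vasseur type inequality}

We now prove Theorem \ref{linear}. The law $\mu=\nu\rho$ satisfies (a) for every $\gamma>1$, and $z=2\nu\sqrt\rho$. So the first assertion is contained in Theorem \ref{main}. For the second we follow the computation of \cite{MV} on the approximate solutions, for which $\mu_j$ is comparable to $\rho_j$.

Define $\Psi_k$ by
$$\Psi_k(0)=0,\qquad\Psi_k'(0)=1,\qquad\Psi_k''(y)=\frac{\chi(y/k)}{1+y}.$$
Then $1\le\Psi_k'\le1+\ln(1+y)$, and $\Psi_k(y)$ tends to $(1+y)\ln(1+y)$ from below. The function $\Phi=\Psi_k(|\xi|^2)$ is admissible. We use \eqref{chain} with $U=\u_j$, and \eqref{appmom} with $\phi=2\Psi_k'(|\u_j|^2)\u_j$.

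The damping and the friction have the good sign. The coefficient of $G_j$ is $\Psi_k(y)-y\Psi_k'(y)$ at $y=|\u_j|^2$, which is bounded by a constant $C_k$. Since $y\Psi_k''(y)\le1$, we have, uniformly in $k$,
$$-\bS_j:\nabla\phi+P_j\Dv\phi\le C\rho_j|\nabla\u_j|^2+C\rho_j^{2\gamma-1}\big(1+\ln(1+|\u_j|^2)\big)^2 .$$
For $\eta\in(0,1)$, Young's inequality bounds the last term by
$$C_\eta\Big(\rho_j\jb{\u_j}^2+\rho_j^{(2\gamma-1-\eta)/(1-\eta)}\Big).$$
By \eqref{b1}, $g=(\rho_j^{\gamma/2}-1)_+$ is bounded in $L^2(0,T;H^1)\cap L^\infty(0,T;L^2)$. So \eqref{GN2} with $r=2$ bounds $\rho_j$ in $L^{\gamma+2\gamma/d}(Q)$. The condition $(d-2)\gamma<d$ says that $2\gamma-1<\gamma+2\gamma/d$. Hence, for small $\eta$, all these terms are bounded in $L^1(Q)$. With \eqref{b3} we get
$$\int_\O\rho_j\Psi_k(|\u_j|^2)(t)\le\int_\O\rho_{0,j}\Psi_k(|\u_{0,j}|^2)+C+\frac{C_k}{\sqrt j},$$
where $C$ does not depend on $j$, $k$ or $t$. We let $j\to\infty$, using \eqref{dataconv} and Fatou's lemma, and then $k\to\infty$. For almost every $t$ this gives
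$$\int_\O\rho(1+|\u|^2)\ln(1+|\u|^2)(t)\le\int_\O\rho_0(1+|\u_0|^2)\ln(1+|\u_0|^2)+C,$$
which proves Theorem \ref{linear}. \qed

\end{document}
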